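\documentclass[letterpaper,reqno]{amsart}
\usepackage{mathtools,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\Dm{\mathbb{D}}
\newcommand\Rm{\mathbb{R}}
\newcommand\Zm{\mathbb{Z}}
\newcommand\Tm{\mathbb{T}}
\newcommand\Xc{\mathcal{X}}
\newcommand\odd{\mathrm{odd}}
\newcommand\id{\mathrm{id}}
\renewcommand\d{\mathrm{d}}
\renewcommand\Re{\operatorname{Re}}

\title{Planar Domains with the Steklov Multiplicities of the Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every nonzero Steklov eigenvalue of the disk is double. The Steklov form of Yau's multiplicity problem asks whether this property singles out the disk. We show that it does not, and we determine all nearby domains which share it. They are parameterized by the odd functions on the circle, and include strictly convex domains which are neither symmetric nor analytic. More generally, the gaps $\sigma_{2k}-\sigma_{2k-1}$ of a domain near the disk can be any small, nonnegative, rapidly decreasing sequence. Near an arbitrary smooth simply connected domain, all but finitely many gaps can be prescribed. In particular, domains with only finitely many simple eigenvalues are dense.
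\end{abstract}
\maketitle

\section{Introduction}

We consider the multiplicities of the Steklov eigenvalues of a planar domain. Throughout, a \emph{domain} is a bounded, simply connected open set $\Omega\subset\Rm^2$ with smooth boundary, scaled to have perimeter $2\pi$. Its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are those of the problem
\[
\Delta U=0\ \text{ in }\Omega,\qquad \partial_\nu U=\sigma U\ \text{ on }\partial\Omega,
\]
that is, of the Dirichlet-to-Neumann map $\Lambda$. We define the \emph{gaps}
\[
\gamma_k(\Omega):=\sigma_{2k}-\sigma_{2k-1},\qquad k\ge1.
\]
On the unit disk $\Dm$ one has $\sigma_{2k-1}=\sigma_{2k}=k$, so all gaps are closed and the multiplicities are $1,2,2,\dots$.

Yau \cite{Yau} asked whether the round two-sphere can be recognized from the multiplicities of its Laplace eigenvalues alone. Zelditch \cite{Zelditch} showed that a metric with these multiplicities must be Zoll, and settled the case of surfaces of revolution. His method was brought to the Steklov problem by Polterovich and Sher \cite{PS}, who used it to prove that the ball is determined by its spectrum among smooth bodies in $\Rm^3$ with connected boundary. In the plane, the disk is determined by its Steklov spectrum \cite{Weinstock,Edward}; see the survey \cite{GP}. Here we ask whether the multiplicities suffice.

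The known results on planar multiplicities are mainly upper bounds and genericity statements. For every domain, $\sigma_{2k-1}$ and $\sigma_{2k}$ equal $k+O(k^{-\infty})$ \cite{Rozenblum,Edward}, with an exponentially small error if the boundary is analytic \cite{PST}. Large eigenvalues are therefore at most double, and bounds for all eigenvalues are given in \cite{KKP}. For a generic metric all eigenvalues are simple \cite{Wang}. The splitting of individual eigenvalues of the disk under perturbation is studied in \cite{VO}. We are not aware of an earlier description of the domains with all gaps closed, or of the sequences which occur as gaps.

For Hill's operator, whose periodic and antiperiodic eigenvalues also come in pairs, these questions have classical answers. If all gaps are closed, the potential is constant \cite{Borg}, and if they decay exponentially, it is analytic \cite{Trubowitz}. Finite-gap potentials are dense \cite{MO}, and the gap lengths can be prescribed \cite{GT}.

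This article shows that the first two statements fail for the Steklov problem, and proves counterparts of the last two. Near the disk, the domains with multiplicities $1,2,2,\dots$ form a graph over the odd functions (Theorem \ref{thm:double}). This resembles Guillemin's theorem on Zoll deformations of the sphere \cite{Guillemin}. All gaps can be prescribed near the disk (Theorem \ref{thm:gaps}), and all high gaps near any domain (Theorem \ref{thm:tails}). Our classification is local, and we do not settle the multiplicity problem in dimensions three and higher.

The reduction to $2\times2$ matrices, the modified Fourier coefficients and the use of submultiplicative weights are adapted from work of Kappeler--Mityagin \cite{KM} and P\"oschel \cite{Poschel} on Hill's operator. In our setting a change of domain alters the principal part of the operator, and the $k$-th gap is governed by frequency $2k$, so one might expect a loss of derivatives. We avoid it by working in arclength and measuring Fourier coefficients in weighted supremum norms. In these norms, both taking a divided difference and restricting its coefficients to the diagonal are bounded operations.

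\section{Statement of main results}\label{sec:main}

\subsection{Preliminaries and notation}\label{sec:prelim}

Let $\Tm=\Rm/2\pi\Zm$, with the $L^2$ inner product for which the functions $e_n(s)=e^{ins}$ are orthonormal, and let $|D|e_n=|n|e_n$. Circle diffeomorphisms preserve orientation and are identified with their lifts to $\Rm$.

A Riemann map $f\colon\Dm\to\Omega$ extends to a diffeomorphism of the closures \cite[Chapter 3]{Pommerenke}. A \emph{boundary correspondence} of $\Omega$ is a circle diffeomorphism $\phi$ such that $s\mapsto f(e^{i\phi(s)})$ has unit speed, for some such $f$.

Conversely, let $\phi$ be a smooth circle diffeomorphism. Let $\Upsilon$ be holomorphic in $\Dm$, with $\Upsilon(0)$ real and $\Re \Upsilon(e^{i\theta})=\log(\phi^{-1})'(\theta)$, and set $f_\phi(z)=\int_0^z e^{\Upsilon}$. By the boundedness of harmonic conjugation on H\"older spaces, $\phi\mapsto f_\phi$ is continuous from $C^3$ to $C^2(\overline\Dm)$, and from $C^\infty$ to $C^\infty(\overline\Dm)$. If $\phi$ comes from a domain, then $f_\phi$ is the corresponding Riemann map up to a rigid motion. Embeddings of $\overline\Dm$ form a $C^1$-open set. Hence every smooth $\phi$ which is $C^3$-close to a boundary correspondence is itself a boundary correspondence, of the domain $\Omega[\phi]:=f_\phi(\Dm)$. By Schwarz reflection, $\partial\Omega[\phi]$ is analytic if and only if $\phi$ is.

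\smallskip
\noindent{\bf Notation.} A \emph{weight} is a nondecreasing function $w\colon[0,\infty)\to[1,\infty)$ such that $w(x+y)\le w(x)w(y)$ and $w(1)\le2$. For $n\in\Zm^d$ with $d\in\{1,2\}$, write $|n|=\sum_i|n_i|$ and $\langle n\rangle=1+|n|$. For a function $h$ on $\Tm^d$, set
\[
\|h\|_{r,w}:=\sup_n\ \langle n\rangle^r w(|n|)\,|\hat h(n)|,\qquad \|h\|_w:=\|h\|_{5,w},\qquad \|h\|:=\|h\|_{5,1}.
\]
We denote by $X_w$ the Banach space of real functions on $\Tm$ with $\|h\|_w<\infty$, and write $X=X_1$. The norm of $X$ controls the $C^3$ norm. Constants denoted by $C$ never depend on the weight.

\subsection{Domains with the multiplicities of the disk}

Let $\Xc$ be the space of smooth real functions $\psi$ on $\Tm$ with $\hat\psi(0)=\hat\psi(\pm1)=0$. For $\psi\in\Xc$ with $\|\psi\|$ small, the domain $\Omega_\psi:=\Omega[\id+\psi]$ is strictly convex. These domains describe a neighborhood of the disk.

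\begin{lemma}\label{lem:normalization}
Every domain sufficiently $C^\infty$-close to $\Dm$ is congruent to some $\Omega_\psi$, where $\psi\in\Xc$ tends to $0$ as the domain tends to $\Dm$. If $\psi,\tilde\psi\in\Xc$ have sufficiently small norms, then $\Omega_\psi$ and $\Omega_{\tilde\psi}$ are congruent if and only if, for some $c\in\Rm$,
\begin{equation}\label{eq:congruence}
\tilde\psi(s)=\psi(s+c)\qquad\text{or}\qquad\tilde\psi(s)=-\psi(c-s).
\end{equation}
\end{lemma}

We call $\eta$ \emph{odd} if $\eta(s+\pi)=-\eta(s)$, and write $\psi_\odd(s)=\frac12(\psi(s)-\psi(s+\pi))$.

\begin{theorem}[Classification near the disk]\label{thm:double}
There exists $\delta>0$ with the following property. For every odd $\eta\in\Xc$ with $\|\eta\|<\delta/4$, there is exactly one $\psi\in\Xc$ with $\|\psi\|\le\delta$ and $\psi_\odd=\eta$ such that $\Omega_\psi$ has Steklov multiplicities $1,2,2,\dots$. Moreover:

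(a) One has $\|\psi-\eta\|\le C\|\eta\|^2$.

(b) The boundary of $\Omega_\psi$ is analytic if and only if $\eta$ is analytic.

(c) Two functions $\eta,\tilde\eta$ give congruent domains if and only if they are related as in \eqref{eq:congruence}. In particular, $\Omega_\psi$ is a disk only if $\eta=0$.
\end{theorem}

To first order, the normal displacement $V$ of $\partial\Omega_\psi$ is given by $\hat V(n)=-in\hat\psi(n)/(1+|n|)$. The tangent directions in (a) are thus the infinitesimal deformations of constant width.

Some members of this family can be written down using symmetry. Take an odd integer $q\ge3$, a small $c>0$, and
\[
f'(z)=(1-c^2)(1+cz^q)^{-2}.
\]
In the variable $z$, the eigenfunctions invariant under rotation by $2\pi/q$ are the real and imaginary parts of the powers of $(z^q+c)/(1+cz^q)$. The other characters of $\Zm/q\Zm$ come in conjugate pairs. Hence all nonzero eigenvalues have even multiplicity, and for small $c$ this multiplicity is two by Proposition \ref{prop:coordinates} below. Theorem \ref{thm:double} shows that neither symmetry nor analyticity is needed.

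\subsection{Prescribing the gaps}

By a \emph{gap sequence} we mean a sequence $(g_k)_{k\ge1}$ of nonnegative numbers with $g_k=O(k^{-p})$ for every $p$. As recalled above, the gaps of any domain form a gap sequence.

\begin{theorem}[All gaps near the disk]\label{thm:gaps}
Let $\delta$ and $\eta$ be as in Theorem \ref{thm:double}, and let $(g_k)$ be a gap sequence with $\sup_k k^3g_k<\delta/500$. Then there is $\psi\in\Xc$ with $\|\psi\|\le\delta$ and $\psi_\odd=\eta$ such that
\[
\gamma_k(\Omega_\psi)=g_k\quad\text{and}\quad\sigma_{2k}<\sigma_{2k+1}\qquad\text{for all }k\ge1.
\]
If $\eta$ is analytic and $g_k$ decays exponentially, the boundary can be taken analytic.
\end{theorem}

\begin{theorem}[High gaps near any domain]\label{thm:tails}
Let $\Omega$ be a domain and $(g_k)$ a gap sequence. There are domains $\Omega_n$, defined for all large $n$ and converging to $\Omega$ in $C^\infty$, such that $\gamma_k(\Omega_n)=g_k$ for all $k\ge n$.
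\end{theorem}

Rapid decay is therefore the only constraint on the tail of the gaps, in any $C^\infty$-open set of domains. Choosing $g_k\in\{0,\epsilon e^{-k}\}$ in Theorem \ref{thm:gaps} and $g_k=0$ in Theorem \ref{thm:tails} gives the following.

\begin{corollary}
(1) Every sequence made of a $1$ followed by blocks $(2)$ and $(1,1)$, in any order, is the sequence of Steklov multiplicities of a strictly convex analytic domain.

(2) Domains for which all but finitely many Steklov eigenvalues are double are $C^\infty$-dense.
\end{corollary}

\subsection{Gap coordinates}

All three theorems follow from the fact that the high even Fourier coefficients of a perturbation can be replaced by quantities which measure the gaps.

\begin{proposition}[Gap coordinates]\label{prop:coordinates}
Let $\phi_0$ be a boundary correspondence. There exist $\delta>0$, which may be taken arbitrarily small, an integer $K\ge1$, and an injective map $\Phi\colon\{\zeta\in X:\|\zeta\|\le\delta\}\to X$ with the following properties.

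(a) One has $\widehat{\Phi(\zeta)}(n)=\hat\zeta(n)$ unless $n=\pm2k$ with $k\ge K$.

(b) If $\zeta$ is smooth, then $\Omega[\phi_0+\phi_0'\zeta]$ is a domain. Its eigenvalues depend continuously on $\zeta$ in the norm of $X$. For $k\ge K$, both $\sigma_{2k-1}$ and $\sigma_{2k}$ lie in $(k-\frac12,k+\frac12)$, and
\begin{equation}\label{eq:gapbound}
2k^2\,|\widehat{\Phi(\zeta)}(2k)|\le\gamma_k\le8k^2\,|\widehat{\Phi(\zeta)}(2k)|.
\end{equation}

(c) The function $\Phi(0)$ is smooth and $\|\Phi(0)\|<\delta/4$. The inverse $\Psi=\Phi^{-1}$ is defined and $2$-Lipschitz on $\{\|y\|<\delta/4\}$. There it maps smooth functions to smooth functions, continuously for the $C^\infty$ topology. If $\phi_0$ and $y$ are analytic, so is $\Psi(y)$.

(d) If $\phi_0=\id$, one can take $K=1$, and $\|\Phi(\zeta)-\zeta\|\le C\|\zeta\|^2$.
\end{proposition}

\noindent{\bf Outline.} Section \ref{sec:kernel} expresses $\Lambda$ through a kernel on $\Tm^2$ and studies how this kernel depends on the domain. Section \ref{sec:reduction} reduces each pair of eigenvalues to a $2\times2$ problem. Proposition \ref{prop:coordinates} is proved in Section \ref{sec:coordinates}, and the three theorems in Section \ref{sec:theorems}. Appendix \ref{sec:normalization} contains the proof of Lemma \ref{lem:normalization}.

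\section{The Dirichlet-to-Neumann map in arclength}\label{sec:kernel}

\subsection{A logarithmic kernel}

For a function $h$ on $\Tm$, define the divided difference
\[
Th(s,t):=\frac{h(s)-h(t)}{e^{is}-e^{it}}.
\]
Expanding $Te_n$ as a finite geometric sum gives
\begin{equation}\label{eq:divided}
\widehat{Th}(a,b)=\begin{cases}\hat h(a+b+1),& a,b\ge0,\\ -\hat h(a+b+1),& a,b<0,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:algebra}
For every weight $w$, one has $\|gh\|_w\le C\|g\|_w\|h\|_w$ on $\Tm$ and on $\Tm^2$, and $\|Th\|_w\le C\|h\|_w$.
\end{lemma}

\begin{proof}
We have $w(|n|)\le w(|l|)w(|n-l|)$. Also $\sum_l\langle l\rangle^{-5}\langle n-l\rangle^{-5}\le C\langle n\rangle^{-5}$, because one of $\langle l\rangle$ and $\langle n-l\rangle$ is at least $\langle n\rangle/2$. This proves the first bound. The second holds because $|a|+|b|\le|a+b+1|+1$ whenever the coefficient \eqref{eq:divided} is nonzero.
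\end{proof}

If $\phi$ is a smooth circle diffeomorphism, then $T(e^{i\phi})$ is smooth, symmetric and nowhere zero. We set
\[
G_\phi:=\log|T(e^{i\phi})|^2,
\]
which is the analogue for circle maps of the classical Grunsky kernel. To any symmetric function $G$ on $\Tm^2$ with $\|G\|<\infty$, real or complex, we associate the Hilbert--Schmidt operator $S=S(G)$ with entries
\begin{equation}\label{eq:S}
S_{jl}=(Se_l,e_j):=-jl\,\hat G(j,-l).
\end{equation}
Symmetry of $G$ gives $S_{jl}=S_{-l,-j}$. If $G$ is also real, then $S$ is self-adjoint.

\begin{lemma}\label{lem:DN}
If $\phi$ is a boundary correspondence of $\Omega$, then $\Lambda=|D|+S(G_\phi)$ in the arclength variable.
\end{lemma}

\begin{proof}
Let $u\in C^\infty(\Tm)$ and $v=u\circ\phi^{-1}$. Conformal invariance of the Dirichlet integral gives $(\Lambda u,u)=\sum_n|n||\hat v(n)|^2$. Since $-\log|e^{i\theta}-e^{i\vartheta}|^2=\sum_{n\ne0}e^{in(\theta-\vartheta)}/|n|$, this equals
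\[
-\frac1{4\pi^2}\iint\log|e^{i\theta}-e^{i\vartheta}|^2\ \overline{v'(\theta)}\,v'(\vartheta)\,\d\theta\,\d\vartheta.
\]
The substitution $\theta=\phi(s)$, $\vartheta=\phi(t)$ turns this into
\[
(\Lambda u,u)=(|D|u,u)-\frac1{4\pi^2}\iint G_\phi(s,t)\,\overline{u'(s)}\,u'(t)\,\d s\,\d t,
\]
and polarization yields \eqref{eq:S}.
\end{proof}

\subsection{Dependence on the domain}

Fix a boundary correspondence $\phi_0$, on which constants may now depend. Put $h_0=e^{i\phi_0}$, $B=1/Th_0$ and $G_0=G_{\phi_0}$. Call a weight $w$ \emph{admissible} if $M(w)\le2M(1)$, where
\[
M(w):=\|h_0\|_{8,w}+\|\phi_0'\|_{8,w}+\|B\|_{8,w}+\|G_0\|_{8,w}.
\]
We write $G(\zeta)=G_\phi$ for $\phi=\phi_0+\phi_0'\zeta$.

\begin{lemma}\label{lem:dependence}
For all sufficiently small $\delta$ and every admissible $w$, the map $\zeta\mapsto G(\zeta)$ is $C$-Lipschitz for $\|\cdot\|_w$ on the ball $\|\zeta\|_w\le\delta$ of $X_w$. For $k\ge1$,
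\begin{equation}\label{eq:diagonal}
\widehat{G(\zeta)}(k,k)=\hat G_0(k,k)+2i\hat\zeta(2k)+E_k\zeta+\widehat{N(\zeta)}(k,k).
\end{equation}
Here $N(0)=0$, the map $N$ is $C\delta$-Lipschitz for $\|\cdot\|_w$, and $E_k$ is real-linear with
\[
|E_k\zeta|\le Ck^{-6}w(2k)^{-1}\|\zeta\|_w.
\]
If $\phi_0=\id$, then $G_0=0$ and $E_k=0$.
\end{lemma}

\begin{proof}
We have
\[
G(\zeta)=G_0+2\Re\log\Big(1+B\,T\big(h_0(e^{i\phi_0'\zeta}-1)\big)\Big).
\]
By Lemma \ref{lem:algebra}, the power series of the exponential and of the logarithm converge for small $\delta$, with bounds uniform in admissible $w$. Separating the linear term gives
\[
G(\zeta)=G_0+2\Re(B\,Tg)+N(\zeta),\qquad g:=ih_0\phi_0'\zeta,
\]
where $N$ is as stated. This also proves the Lipschitz bound for $G$.

It remains to compute
\[
\widehat{B\,Tg}(\pm k,\pm k)=\sum_{a,b}\hat B(a,b)\,\widehat{Tg}(\pm k-a,\pm k-b).
\]
By \eqref{eq:divided}, the last factor equals $\pm\hat g(\pm2k+1-a-b)$ when $|a|+|b|<k$, and its modulus never exceeds the modulus of that number. If we replace it by that number for all $(a,b)$, the sum becomes $\pm$ the Fourier coefficient of order $\pm2k+1$ of $B(s,s)g(s)$. Since $Th_0(s,s)=\phi_0'h_0e^{-is}$, we have $B(s,s)g(s)=ie^{is}\zeta(s)$. The modified sum is therefore $\pm i\hat\zeta(\pm2k)$.

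To bound the error, note that $w(2k)\le2\,w(|a|+|b|)\,w(|\pm2k+1-a-b|)$. Hence the error is at most
\[
2\sum_{|a|+|b|\ge k}|\hat B(a,b)|\,|\hat g(\pm2k+1-a-b)|
\le\frac{4\|B\|_{8,w}\|g\|_w}{w(2k)}\sum_{n\in\Zm^2,\ |n|\ge k}\langle n\rangle^{-8}
\le\frac{C\|\zeta\|_w}{k^6\,w(2k)}.
\]
The $(k,k)$ coefficient of $2\Re(B\,Tg)$ is $\widehat{B\,Tg}(k,k)+\overline{\widehat{B\,Tg}(-k,-k)}$. As $\zeta$ is real, \eqref{eq:diagonal} follows. If $\phi_0=\id$, then $B=1$ and the error vanishes.
\end{proof}

\section{Reduction to a $2\times2$ problem}\label{sec:reduction}

The following lemma attaches to each pair of eigenvalues a complex number whose modulus is comparable to the gap. Its constants are absolute.

\begin{lemma}\label{lem:reduction}
There is a constant $C_0$ with the following property. Let $w$ be a weight, $m>0$, and $k\ge C_0m$ a positive integer. To each symmetric $G$ with $\|G\|_w\le m$ one can assign a number
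\[
z_k(G)=k^2\hat G(k,k)+r_k(G),
\]
independent of $w$ and $m$, such that:

(a) One has $|r_k(G)|\le Cm^2k^{-5}w(2k)^{-1}$. On the ball $\|G\|_w\le m/2$, the function $r_k$ is Lipschitz with constant $Cmk^{-5}w(2k)^{-1}$.

(b) Let $G$ be real, and let $\sigma_0\le\sigma_1\le\cdots$ be the eigenvalues of $|D|+S(G)$. Then $\sigma_{2k-1}$ and $\sigma_{2k}$ lie in $(k-\frac12,k+\frac12)$, and
\[
|z_k(G)|\le\sigma_{2k}-\sigma_{2k-1}\le4|z_k(G)|.
\]
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto the span of $e_k$ and $e_{-k}$. For complex $\lambda$ with $|\lambda-k|\le\frac12$, define $R=R(\lambda)$ by $RP=0$ and $Re_l=(\lambda-|l|)^{-1}e_l$ for $|l|\ne k$. For such $l$ we have $|\lambda-|l||\ge\frac12||l|-k|$, so $\|R\|_{\rm op}\le2$. By \eqref{eq:S},
\[
|S_{jl}|\le\frac{m}{(1+|j|+|l|)^3\,w(|j|+|l|)}.
\]
Bounding operator norms by Hilbert--Schmidt norms, we get
\begin{equation}\label{eq:HS}
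\|SP\|_{\rm op}+\|PS\|_{\rm op}\le\frac{Cm}{k^{5/2}w(k)},\qquad
\|RS\|_{\rm op}^2\le Cm^2\sum_{|l|\ne k}\frac{\langle l\rangle^{-5}}{(|l|-k)^2}\le\frac{Cm^2}{k^2}.
\end{equation}
For the last inequality, split the sum at $|l|=k/2$.

Choose $C_0$ so large that $\|RS\|_{\rm op}\le\frac12$, and that the operator
\[
F(\lambda):=PS(1-RS)^{-1}P=\sum_{n\ge0}PS(RS)^nP
\]
has norm at most $\frac1{64}$. The equation $(|D|+S)u=\lambda u$ is equivalent to the two equations $u-Pu=RSu$ and $(\lambda-k)Pu=PSu$. Thus $P$ maps its solution space isomorphically onto the kernel of $\lambda-k-F(\lambda)$ in the range of $P$. Moreover, $F-PSP=PS(1-RS)^{-1}RSP$. By \eqref{eq:HS} and $w(2k)\le w(k)^2$,
\begin{equation}\label{eq:correction}
\|F(\lambda)-PSP\|_{\rm op}\le4\|PS\|_{\rm op}\|SP\|_{\rm op}\le\frac{Cm^2}{k^5\,w(2k)}.
\end{equation}

The symmetry $S_{jl}=S_{-l,-j}$ is shared by $R$, hence by every $S(RS)^n$. The two diagonal entries of $F(\lambda)$ are therefore equal. Call them $a(\lambda)$, and put $b(\lambda)=(F(\lambda)e_{-k},e_k)$. By Cauchy's estimate, $|a'|$ and $|b'|$ are at most $\frac1{16}$ on the disk $|\lambda-k|\le\frac14$. So $\lambda\mapsto k+a(\lambda)$ is a contraction of this disk. Let $\lambda_k$ be its fixed point, and define
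\[
z_k(G):=b(\lambda_k).
\]

Since $S_{k,-k}=k^2\hat G(k,k)$, the first bound in (a) follows from \eqref{eq:correction}. The fixed point is a uniform limit of iterates, so $r_k$ is holomorphic along complex lines in the ball $\|G\|_w<m$. Cauchy's estimate then gives the Lipschitz bound.

For (b), let $G$ and $\lambda$ be real, so that $F(\lambda)$ is Hermitian. The eigenvalues in $[k-\frac12,k+\frac12]$ are the solutions of
\[
\lambda=k+a(\lambda)\pm|b(\lambda)|,
\]
and they lie within $\frac1{32}$ of $k$. For each sign, the right side is a $\frac18$-contraction of $[k-\frac14,k+\frac14]$, so there is exactly one solution $\lambda^\pm$. Subtracting the equation for $\lambda_k$ gives
\[
\big|\lambda^\pm-\lambda_k\mp|z_k|\big|\le\tfrac18|\lambda^\pm-\lambda_k|,
\qquad\text{hence}\qquad
\tfrac{16}9|z_k|\le\lambda^+-\lambda^-\le\tfrac{16}7|z_k|.
\]
If $z_k=0$, then $F(\lambda_k)$ is scalar and $\lambda_k$ is a double eigenvalue. Otherwise $\lambda^-$ and $\lambda^+$ are distinct simple eigenvalues.

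Finally, the same argument applies to $tG$ for $t\in[0,1]$. Thus $k-\frac12$ is never an eigenvalue of $|D|+tS$, and the number of eigenvalues below it keeps its value $2k-1$ from $t=0$. It follows that $\lambda^-=\sigma_{2k-1}$ and $\lambda^+=\sigma_{2k}$.
\end{proof}

\section{Gap coordinates - Proof of Proposition \ref{prop:coordinates}}\label{sec:coordinates}

\noindent{\bf Definition of $\Phi$.} Take $\delta$ small enough for Lemma \ref{lem:dependence}. By Section \ref{sec:prelim}, we may also assume that $\phi_0+\phi_0'\zeta$ is a boundary correspondence for every smooth $\zeta$ with $\|\zeta\|\le\delta$.

By Lemma \ref{lem:dependence}, there is $m$ such that $\|G(\zeta)\|_w\le m/2$ whenever $w$ is admissible and $\|\zeta\|_w\le\delta$. In general we take $m$ independent of $\delta$. When $\phi_0=\id$, we take $m=C\delta$. Let $K\ge C_0m$ be a positive integer. Define $\Phi(\zeta)$ to be the real function which satisfies (a) and
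\[
\widehat{\Phi(\zeta)}(2k):=\frac{z_k(G(\zeta))}{2ik^2},\qquad k\ge K.
\]
Part (b) follows from Lemmas \ref{lem:DN} and \ref{lem:reduction}. The eigenvalues are continuous in $\zeta$ because $\|S(G)-S(\tilde G)\|_{\rm op}\le C\|G-\tilde G\|$.

\smallskip
\noindent{\bf Inversion.} The function $\Phi(\zeta)-\zeta$ contains only the frequencies $\pm2k$ with $k\ge K$. By \eqref{eq:diagonal}, its coefficient of order $2k$ is
\[
\frac1{2i}\Big(\hat G_0(k,k)+E_k\zeta+\widehat{N(\zeta)}(k,k)+k^{-2}r_k(G(\zeta))\Big).
\]
The norm $\|\cdot\|_w$ gives the same factor $\langle2k\rangle^5w(2k)$ to the frequency $2k$ on $\Tm$ and to the frequency $(k,k)$ on $\Tm^2$. Hence, on the ball $\|\zeta\|_w\le\delta$ and uniformly in admissible $w$,
\begin{equation}\label{eq:lip}
\operatorname{Lip}(\Phi-\id)\le C\big(K^{-1}+\delta+mK^{-2}\big),\qquad
\|\Phi(0)\|_w\le C\big(K^{-3}+m^2K^{-2}\big).
\end{equation}
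Choose $\delta$ small and then $K$ large, so that these quantities are at most $\frac12$ and $\delta/8$, respectively.

When $\phi_0=\id$, we have $E_k=0$, $m=C\delta$ and $\Phi(0)=0$. The first bound in \eqref{eq:lip} then improves to $C\delta$, so $K=1$ is allowed for small $\delta$. Applying this bound on the ball of radius $\|\zeta\|$ proves (d).

In both cases $\Phi$ is injective on the ball. If $\|y\|_w<\delta/4$, the map $\zeta\mapsto y-(\Phi(\zeta)-\zeta)$ is a contraction of $\{\|\zeta\|_w\le\delta\}$. Its fixed point solves $\Phi(\zeta)=y$ and is a $2$-Lipschitz function of $y$ in $X_w$. For $w=1$ this defines $\Psi$. For any other admissible $w$, the fixed point also equals $\Psi(y)$, because $\|\cdot\|\le\|\cdot\|_w$ and $\Phi$ is injective.

\smallskip
\noindent{\bf Regularity.} Let $y$ be smooth with $\|y\|<\delta/4$, fix $p\ge1$, and put $w_\epsilon(x)=(1+\epsilon x)^p$. For every smooth $h$, we have $\|h\|_{r,w_\epsilon}\to\|h\|_{r,1}$ as $\epsilon\to0$. For small $\epsilon$, the function $w_\epsilon$ is therefore an admissible weight and $\|y\|_{w_\epsilon}<\delta/4$. So $\Psi(y)\in X_{w_\epsilon}$, and $\Psi$ is Lipschitz near $y$ in that space.

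Since $p$ is arbitrary, $\Psi(y)$ is smooth and $\Psi$ is continuous for the $C^\infty$ topology. The same weights in \eqref{eq:lip} show that $\Phi(0)$ is smooth. If $\phi_0$ and $y$ are analytic, then so are $h_0$, $B$ and $G_0$, and the argument applies with $w_\epsilon(x)=e^{\epsilon x}$. This proves (c). \qed

\section{Prescribing the gaps - Proofs of Theorems \ref{thm:double}, \ref{thm:gaps} and \ref{thm:tails}}\label{sec:theorems}

\begin{proof}[Proof of Theorem \ref{thm:double}]
Apply Proposition \ref{prop:coordinates} with $\phi_0=\id$ and $K=1$. Take $\delta$ small enough for strict convexity and for Lemma \ref{lem:normalization}. Let $\psi$ be smooth with $\|\psi\|\le\delta$. The pairs of eigenvalues lie in disjoint intervals, so the multiplicities are $1,2,2,\dots$ exactly when all gaps vanish. By \eqref{eq:gapbound}, this means that $\widehat{\Phi(\psi)}(2k)=0$ for all $k\ge1$.

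The map $\Phi$ preserves the mean and the odd part. The conditions on $\psi$ in the theorem are thus equivalent to $\Phi(\psi)=\eta$, whose only solution is the smooth function $\psi=\Psi(\eta)$.

Since $\|\psi\|\le2\|\eta\|$, part (a) follows from Proposition \ref{prop:coordinates}(d). If $\eta$ is analytic, then so is $\psi$, and the converse holds because $\eta=\psi_\odd$. This proves (b). The transformations \eqref{eq:congruence} preserve $\Xc$ and its norm, and they commute with taking odd parts. Part (c) therefore follows from Lemma \ref{lem:normalization} and uniqueness.
\end{proof}

Estimate \eqref{eq:gapbound} determines the gaps only up to bounded factors. A fixed point argument removes these factors.

\begin{lemma}\label{lem:exact}
In the setting of Proposition \ref{prop:coordinates}, let $y$ be smooth with $\|y\|<\delta/4$, and let $n\ge K$. Let $(g_k)$ be a gap sequence with $\sup_{k\ge n}k^3g_k<\delta/500$. For $t=(t_k)_{k\ge n}$ in $Q:=\prod_{k\ge n}[\frac14,1]$, define $y_t$ by
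\[
\hat y_t(\pm2k)=\frac{t_kg_k}{2k^2}\quad(k\ge n),\qquad \hat y_t(j)=\hat y(j)\quad\text{for all other }j.
\]
Then for some $t\in Q$, the domain $\Omega[\phi_0+\phi_0'\Psi(y_t)]$ satisfies $\gamma_k=g_k$ for all $k\ge n$.
\end{lemma}

\begin{proof}
The function $y_t$ is real and smooth. Since $\langle2k\rangle^5/(2k^2)\le122k^3$, we have $\|y_t\|<\delta/4$. Let $\gamma_k(t)$ be the gaps of the corresponding domain. By \eqref{eq:gapbound},
\[
t_kg_k\le\gamma_k(t)\le4t_kg_k,\qquad k\ge n.
\]
In particular, $\gamma_k(t)=0$ if $g_k=0$. Define $\Theta\colon Q\to Q$ by $\Theta(t)_k=t_kg_k/\gamma_k(t)$ if $g_k>0$, and $\Theta(t)_k=1$ otherwise.

In the product topology, $Q$ is compact and convex. The map $t\mapsto y_t$ is continuous into $X$, because $k^3g_k\to0$. Hence each $\gamma_k(t)$ is continuous, and so is $\Theta$. By the Schauder--Tychonoff theorem, $\Theta$ has a fixed point $t$, at which $\gamma_k(t)=g_k$ for all $k\ge n$.
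\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Apply Lemma \ref{lem:exact} with $\phi_0=\id$, $n=1$ and $y=\eta$, and set $\psi=\Psi(y_t)$. By Proposition \ref{prop:coordinates}(a), we have $\psi\in\Xc$ and $\psi_\odd=\eta$. Part (b) of that proposition gives $\sigma_{2k}<\sigma_{2k+1}$. If $\eta$ is analytic and $g_k$ decays exponentially, then $y_t$ is analytic, and so is $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tails}]
Let $\phi_0$ be a boundary correspondence of $\Omega$. After a rigid motion, $\Omega=\Omega[\phi_0]$. For every large $n$, Lemma \ref{lem:exact} applies with $y=\Phi(0)$. It gives a function $y^{(n)}=y_t$ and a domain $\Omega_n=\Omega[\phi_0+\phi_0'\Psi(y^{(n)})]$ with the required gaps. The Fourier coefficients of $y$ and the sequence $(g_k)$ decay rapidly, so $y^{(n)}\to y$ in $C^\infty$. Hence $\Psi(y^{(n)})\to\Psi(\Phi(0))=0$ in $C^\infty$, and $\Omega_n\to\Omega$.
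\end{proof}

\appendix

\section{M\"obius normalization: proof of Lemma \ref{lem:normalization}}\label{sec:normalization}

If $\phi$ is one boundary correspondence of $\Omega$, the others are the maps $\mu\circ\phi(\cdot+c)$. Here $c\in\Rm$, and $\mu$ is a lift of the boundary map of an automorphism of $\Dm$. The mirror image of $\Omega$ has boundary correspondence $-\phi(-s)$. So \eqref{eq:congruence} implies congruence.

Parameterize the maps $\mu$ near the identity by $p\in\Rm^3$, so that
\[
\mu_p(\theta)=\theta+p_0+p_1\cos\theta+p_2\sin\theta+O(|p|^2).
\]
Let $J_\phi(p)\in\Rm^3$ be the coefficients of $1$, $\cos s$ and $\sin s$ in $\mu_p\circ\phi-\id$. Then $J_\id(p)=p+O(|p|^2)$, and $J_\phi\to J_\id$ in $C^1$ near $p=0$ as $\phi\to\id$ uniformly. By the inverse function theorem, there is a ball $W$ about $0$ in which $J_\phi$ has exactly one zero for every $\phi$ uniformly close to $\id$. This zero tends to $0$ as $\phi\to\id$.

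If $\Omega\to\Dm$ in $C^\infty$, its normalized Riemann maps converge to the identity in $C^\infty(\overline\Dm)$, by the Kellogg--Warschawski estimates. We can thus choose boundary correspondences $\phi\to\id$ in $C^\infty$. Taking for $p$ the zero of $J_\phi$, the function $\psi=\mu_p\circ\phi-\id$ lies in $\Xc$ and tends to $0$. This proves the first assertion.

Suppose now that $\Omega_\psi$ and $\Omega_{\tilde\psi}$ are congruent. After transforming $\psi$ as in \eqref{eq:congruence}, we have $\id+\tilde\psi=\mu\circ(\id+\psi)$ for some $\mu$. If both norms are small, then $\mu$ is uniformly close to the identity, so $\mu=\mu_p$ with $p\in W$. Both $0$ and $p$ are zeros of $J_{\id+\psi}$. Hence $p=0$ and $\tilde\psi=\psi$. \qed

\end{document}
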